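\documentclass[11pt, a4paper]{article}
\usepackage[margin = 1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\algrenewcommand\algorithmicrequire{\textbf{Input:}}

\newcommand{\eps}{\varepsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Poly}{\mathrm{poly}}

\title{Constant Update Time for Decremental Matching \\ in General Graphs via Budgeted Prices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show how to maintain a $(1-\varepsilon)$-approximate maximum matching of a general graph under edge deletions in $O(1/\varepsilon^{4})$ expected amortized time.
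The algorithm is always correct, and its time bound holds against an adaptive adversary.
To our knowledge, this is the first bound independent of the number of vertices, even for bipartite graphs and even with an arbitrary dependence on $\varepsilon$.
For unweighted graphs, our total time $O(n + m/\varepsilon^4)$ improves on the bound $(m/\varepsilon^{8} + n/\varepsilon^{47}) \cdot \mathrm{poly}(\log n)$ of Chen~['26].

We start from the budgeted prices that Terao~['26] introduced for semi-streaming matching.
We accumulate such prices over time, and let every edge sleep for a random period proportional to its slack.
The same prices also give a deterministic algorithm for edge insertions in general graphs with $\mathrm{poly}(1/\varepsilon)$ amortized time, which was previously known for bipartite graphs.
\end{abstract}

\section{Introduction} \label{sec:introduction}

In the decremental matching problem, we are given a graph $G = (V, E)$ with $n$ vertices and $m$ edges, and an adversary deletes the edges one at a time.
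After each deletion, the algorithm must hold a $(1-\eps)$-approximate maximum matching of the remaining graph.
The amortized update time is the total time divided by $m$, apart from $O(n)$ time for initialization.
The adversary is \emph{adaptive} if it may choose each deletion after seeing all earlier outputs.
In the incremental problem, the graph starts empty and $m$ edges are inserted instead.

For insertions, an update time independent of $n$ has been known for several years.
Grandoni, Leonardi, Sankowski, Schwiegelshohn, and Solomon~\cite{GLSSS19} achieved $(1/\eps)^{O(1/\eps)}$ in general graphs, and Blikstad and Kiss~\cite{BK23} achieved $\Poly(1/\eps)$ in bipartite graphs.

For deletions in bipartite graphs, Bernstein, Probst Gutenberg, and Saranurak~\cite{BPS20} obtained $\Poly(\log n, 1/\eps)$ update time by congestion balancing.
Jambulapati, Jin, Sidford, and Tian~\cite{JJST22} improved this to $\eps^{-3} \cdot \Poly(\log n)$ by entropy regularization.

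For deletions in general graphs, Assadi, Bernstein, and Dudeja~\cite{ABD22} gave a randomized algorithm whose update time is polylogarithmic in $n$ and exponential in $\Poly(1/\eps)$.
The algorithm of Chen, Sidford, and Tu~\cite{CST25}, with the rounding of Bernstein et al.~\cite{BCDLST25}, has total time $(m/\eps^{20} + n/\eps^{41}) \cdot \Poly(\log n)$.
Very recently, Chen~\cite{Chen26} obtained total time $(m/\eps^{8} + n/\eps^{47}) \cdot \Poly(\log n)$.
These two algorithms are also randomized, and they allow polynomially bounded weights.

All of these decremental bounds grow with $n$.
To our knowledge, it has been open whether constant update time is possible for every fixed $\eps$, even in bipartite graphs.
We prove that it is possible in all graphs.

\begin{theorem} \label{thm:main}
    For every $\eps \in (0, 1/2]$, a randomized algorithm explicitly maintains a $(1-\eps)$-approximate maximum matching of a general graph under edge deletions in expected total time $O(n + m/\eps^4)$.
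    The approximation guarantee always holds, and the time bound holds against an adaptive adversary.

    More generally, for weights in $\{1, \ldots, W\}$, it maintains a $(1-\eps)$-approximate maximum weight matching in expected total time $O(n + m (W/\eps)^4 \log (2W))$.
\end{theorem}

Our starting point is the \emph{budgeted price approach} of Terao~\cite{Terao26}.
It summarizes a stored subgraph by vertex prices alone.
The prices may leave some stored edges uncovered, and a quantity called the budget pays for those edges.
Terao showed that there are always prices with nearly optimal budget, small Euclidean norm, and small total violation on the stored edges.

\textbf{Our algorithm repeatedly computes a matching and budgeted prices on the edges that are awake, and then sends each of these edges to sleep for a random time proportional to its slack.}
Since prices live on vertices, the slack of an edge can be recovered in constant time, however long the edge has slept.
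Since they have small norm and small violation, prices computed on the awake edges also nearly cover the sleeping ones.
As a result, the slacks tend to grow, and an edge wakes up only $\Poly(1/\eps)$ times on average.

Budgeted prices also give $\Poly(1/\eps)$ update time for insertions in general graphs.
For unweighted graphs, the next theorem replaces the factor $\log^3 n$ in the incremental bound of Chen~\cite{Chen26} by $\log(1/\eps)$.

\begin{theorem} \label{thm:incremental}
    For every $\eps \in (0, 1/2]$, a deterministic algorithm explicitly maintains a $(1-\eps)$-approximate maximum matching of a general graph under $m$ edge insertions in total time $O(n + (m/\eps^3 + \mu/\eps^6) \log(1/\eps))$, where $\mu \le m$ is the final maximum matching size.
    For weights in $\{1, \ldots, W\}$, the same holds with $W/\eps$ in place of $1/\eps$ in the time bound.
\end{theorem}

\subsection{Additional Related Work}

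The definitions of residuals and budgets, inequality~\eqref{eq:budget}, and the treatment of small and large odd sets in Lemma~\ref{lemma:price} are weighted forms of ideas in~\cite{Terao26}.

Keeping a matching until it has lost an $\eps$ fraction of its value is the lazy scheme of Gupta and Peng~\cite{GP13}.
Solving a random sample and then favoring the violated constraints goes back to Clarkson~\cite{Clarkson95}, and Assadi~\cite{Assadi25} applied it to streaming matching.
Assadi, Bernstein, and Dudeja~\cite{ABD22} already used approximate duals of sampled subgraphs for decremental matching.
As in congestion balancing~\cite{BPS20}, we compare against a matching that survives a whole phase.
Lazy evaluation of slowly changing constraints is common in solvers for positive linear programs; see, e.g., Young~\cite{Young14}.

The matching algorithms of~\cite{BPS20, ABD22, Assadi25} double the importance of violated edges, and they may sweep over the graph a logarithmic number of times.
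Our new ingredient is the sleeping rule, together with its analysis by a logarithmic barrier, which avoids these sweeps.

Our incremental algorithm resumes an optimization whenever its certificate fails, as does that of Chen~\cite{Chen26}.
Its analysis uses the regret calculation for composite online gradient descent~\cite{DSST10}.

\section{Preliminaries} \label{sec:preliminaries}

\paragraph{Notation.}
Graphs are simple, and subgraphs are given by their edge sets.
We divide all weights by $W$, so that $w(e) \in \{1/W, 2/W, \ldots, 1\}$.
The unweighted case is $W = 1$.
Let $\nu(H)$ be the largest weight $w(M) = \sum_{e \in M} w(e)$ of a matching $M \subseteq H$.
Then $W \nu(H)$ is an integer, and every matching in $H$ has at most $W\nu(H)$ edges.
The set of endpoints of the edges of $H$ is $V(H)$.
For $y \in \bR^V$ and $S \subseteq V$, we put $y(S) := \sum_{v \in S} y_v$.
This includes the case where $S$ is an edge.

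Throughout, $\delta$ is the largest power of two with $\delta \le \eps / (300 W)$, and $\lambda := \log_2 (1/\delta)$.

\paragraph{Model.}
We use a word RAM with $O(\log(nW/\eps))$-bit words, which draws a uniform integer from a given range in constant expected time.
A deletion is specified by a pointer to the edge.
(A static hash table provides these pointers if edges are specified by their endpoints.)
The adversary sees the outputs, but not the private memory of the algorithm.

\paragraph{Contraction Inequality.}
We need one standard fact on random signs.

\begin{lemma}[see Lemma~26.9 of \cite{SSBD14}] \label{lemma:contraction}
    Let $\mathcal{A} \subseteq \bR^k$ be nonempty and bounded, let $\phi_1, \ldots, \phi_k : \bR \to \bR$ be $1$-Lipschitz, and let $\xi_1, \ldots, \xi_k$ be independent uniform signs. Then
    \begin{equation*}
        \bE \sup_{a \in \mathcal{A}} \sum_{i} \xi_i \phi_i(a_i) \ \le\ \bE \sup_{a \in \mathcal{A}} \sum_{i} \xi_i a_i .
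    \end{equation*}
\end{lemma}

\subsection{Known Algorithms for Weighted Matching}

An \emph{odd-set cover} of $H$ consists of a vector $u \in \bR_{\ge 0}^V$ and numbers $z_S \ge 0$ for the odd sets $S \subseteq V$ with $|S| \ge 3$, such that $u(e) + \sum_{S \supseteq e} z_S \ge w(e)$ for all $e \in H$.
Its \emph{value} is $u(V) + \sum_S z_S (|S| - 1)/2$, which is an upper bound on $\nu(H)$.

\begin{lemma}[The scaling algorithm in Section~3 of \cite{DP14}] \label{lemma:static}
    Let $H$ have positive weights which, up to a common factor, are integers at most $W'$.
    In time $O((|H| + 1) \delta^{-1} \log (2W'))$, a deterministic algorithm finds a matching $M \subseteq H$ and an odd-set cover of $H$ of value at most $(1+\delta) w(M)$.
    The cover is supported on $V(H)$, and the sets with $z_S > 0$ form a laminar family, given as a forest.\footnote{Duan and Pettie state their theorem for the matching, and the cover is the dual solution in their proof. With accuracy $\eps'$, their algorithm ends with every edge covered to at least $(1-\eps')$ times its weight, every matched edge covered to at most $1 + O(\eps')$ times its weight, dual value zero at the free vertices, and $(|S|-1)/2$ matched edges in each blossom $S$. Multiplying the duals by $1 + 2\eps'$, for a small enough $\eps' = \Theta(\delta)$, gives the form stated here.}
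\end{lemma}

The next lemma is needed only for Theorem~\ref{thm:incremental}.

\begin{lemma}[From Theorem~2 of \cite{FKMSZ05}] \label{lemma:online}
    A deterministic algorithm receives weighted edges one at a time, spends $O(1)$ time on each, and always holds a matching with at least $1/6$ of the maximum weight of a matching among the edges received.
\end{lemma}

\section{Budgeted Prices under Deletions} \label{sec:algorithm}

This section proves Theorem~\ref{thm:main}.
We first recall the two notions that we take from~\cite{Terao26}.

\subparagraph*{Prices.}
For a \emph{price vector} $y \in [0,1]^V$, the \emph{residual} of an edge $e$ is $r_y(e) := \max\{w(e) - y(e), 0\} \in [0,1]$.
For an edge set $F$, let $r_y(F)$ be the sum of the residuals of its edges.

\subparagraph*{Budgets.}
The \emph{budget} of $y$ on $H$ is
\begin{equation*}
    C_H(y) := y(V) + \max \{ r_y(M) \mid M \subseteq H \text{ is a matching} \} .
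\end{equation*}
Let $N$ be any matching, not necessarily contained in $H$.
Its edges are disjoint, and $N \cap H$ is a matching in $H$. Hence
\begin{equation} \label{eq:budget}
    \sum_{e \in N} y(e) + r_y(N \cap H) \ \le\ C_H(y) .
\end{equation}

Good prices can be found in linear time for fixed $\delta$, as we show in Section~\ref{sec:prices}.

\begin{lemma} \label{lemma:price}
    A deterministic procedure $\textsc{Price}(H)$ runs in time $O((|H|+1) \delta^{-1} \log(2W))$ and returns a matching $M \subseteq H$ and a price vector $y$ supported on $V(H)$ such that
    \begin{equation*}
        C_H(y) \le (1 + 3\delta) w(M), \qquad r_y(H) \le \frac{2 w(M)}{\delta}, \qquad \|y\|_2^2 \le 2 w(M) .
    \end{equation*}
\end{lemma}

\subsection{Watch Procedure} \label{sec:watch}

The procedure $\textsc{Watch}(F, K)$ receives an edge set $F$ and an integer $K \ge 1$ such that $U := K/W$ is an upper bound on $\nu(F)$.
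In particular, every matching in $F$ has at most $K$ edges and weight at most $K$.
The procedure serves deletions with matchings of weight close to $U$.
When it stops, either many edges have been deleted, or the upper bound can be lowered.
Below, $F$ always means the set at the start of the call, and an edge is \emph{alive} until it is deleted.

\begin{proposition} \label{prop:watch}
    Suppose that $\nu(F) \le U$. Then $\textsc{Watch}(F, K)$ has the following properties.
    \begin{enumerate}[(i)]
        \item Whenever it waits for a deletion, its output is a matching of alive edges of weight at least $U - 15 \delta K$.
        \item If it returns $\mathsf{spent}$, then $F \ne \emptyset$ and at least $\delta^2 \lambda |F| / 2$ edges were deleted during the call.
        \item If it returns $\mathsf{low}$, then every matching of alive edges of $F$ has weight less than $U - 2\delta K$.
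        \item Its expected running time against an adaptive adversary is $O((|F| + 1) \lambda \delta^{-2} \log(2W))$.
    \end{enumerate}
\end{proposition}

\subparagraph*{Parameters.}
The initial slack and the number of rounds are
\begin{equation*}
    s := \max \left\{ 1, \left\lceil \frac{\delta^2 \lambda |F|}{K} \right\rceil \right\} \qquad \text{and} \qquad T := \frac{s}{\delta} .
\end{equation*}

\subparagraph*{Slacks and alarms.}
Every edge of $F$ has an \emph{alarm}, which is the next round in which it wakes up.
Let $F_t$ be the set of edges of $F$ alive at the start of round $t$, and let $H_t \subseteq F_t$ consist of those whose alarm is $t$.
Round $t$ computes $(M_t, y_t) := \textsc{Price}(H_t)$.
The \emph{credit} of an edge $e \in F_t$ in this round is
\begin{equation*}
    c_t(e) := \begin{cases} y_t(e) + r_{y_t}(e) & \text{if } e \in H_t, \\ y_t(e) & \text{otherwise.} \end{cases}
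\end{equation*}
Its \emph{slack} is defined by $\sigma_0(e) := s$ and $\sigma_t(e) := \sigma_{t-1}(e) + c_t(e) - w(e) + \delta$.
Thus, a slack increases by at most $3$ in a round, and
\begin{equation} \label{eq:step}
    \sigma_t(e) - \sigma_{t-1}(e) \ \ge\ \begin{cases} \delta & \text{if } e \in H_t, \\ \delta - r_{y_t}(e) & \text{otherwise.} \end{cases}
\end{equation}

At time $a = 0$, and in every round $a$ with $e \in H_a$, the edge $e$ begins a \emph{nap}.
The \emph{window} of the nap is $\ell := \lceil \sigma_a(e) / 2 \rceil$.
The edge draws $\tau$ uniformly from $\{1, \ldots, \ell\}$ with fresh randomness and sets its alarm to $a + \tau$.
The \emph{rounds of the nap} are those $t \in \{a+1, \ldots, a + \tau\}$ with $t \le T$ and $e \in F_t$.
For each such $t$, we write $\ell_t(e) := \ell$.
The naps of $e$ partition the rounds $t$ with $e \in F_t$.

The slacks of sleeping edges are not stored.
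We keep the sum $Y$ of all price vectors so far and, for each edge $e$, the sum $b_e$ of its residuals over the rounds in which it was awake.
Then $\sigma_t(e) = s + Y(e) + b_e - t(w(e) - \delta)$ can be evaluated in constant time.
Algorithm~\ref{alg:watch} gives the full procedure.
In the analysis, $M_t$ denotes the matching as computed, before any later deletion.

\begin{algorithm}[t]
    \caption{$\textsc{Watch}(F, K)$} \label{alg:watch}
    \begin{algorithmic}[1]
        \Require An edge set $F$ and an integer $K \ge 1$ with $\nu(F) \le U = K/W$.
        \State $Y_v \gets 0$ for all $v \in V(F)$.
        \For{$e \in F$}
            \State $b_e \gets 0$, and draw the alarm of $e$ uniformly from $\{1, \ldots, \lceil s/2 \rceil\}$.
        \EndFor
        \For{$t = 1, 2, \ldots, T$}
            \State Let $H_t$ be the set of alive edges whose alarm is $t$.
            \State $(M_t, y_t) \gets \textsc{Price}(H_t)$ and $Y \gets Y + y_t$.
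            \For{$e \in H_t$}
                \State $b_e \gets b_e + r_{y_t}(e)$ and $\sigma \gets s + Y(e) + b_e - t (w(e) - \delta)$.
                \State Draw the alarm of $e$ uniformly from $\{t + 1, \ldots, t + \lceil \sigma/2 \rceil\}$.
            \EndFor
            \If{$w(M_t) \ge U - 14 \delta K$} \Comment{round $t$ is \emph{successful}}
                \State Make a copy of $M_t$ the output matching.
                \While{the output has weight at least $U - 15 \delta K$} \label{line:serve}
                    \State Wait for a deletion, and remove the edge from the output if it is there.
                \EndWhile
            \EndIf
        \EndFor
        \State \Return $\mathsf{spent}$ if at least $T/2$ rounds were successful, and $\mathsf{low}$ otherwise.
    \end{algorithmic}
\end{algorithm}

The proof of Proposition~\ref{prop:watch} rests on four lemmas.
The first two hold for every outcome of the random choices, and the last two bound the expected work.

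\begin{lemma} \label{lemma:slack}
    We have $\sigma_t(e) \ge 1$ for all $t$ and all $e \in F_t$. Moreover,
    \begin{equation} \label{eq:barrier}
        \sum_{t=1}^{T} \sum_{e \in F_t} \frac{\delta/4 - 2 r_{y_t}(e)}{\ell_t(e)} \ \le\ |F| \ln \frac{4}{\delta} .
    \end{equation}
\end{lemma}

\begin{proof}
    Fix an edge $e$, and consider a nap that begins with slack $\sigma \ge 1$.
    Its window $\ell = \lceil \sigma/2 \rceil$ satisfies $\ell \le \sigma \le 2\ell$ and $\ell - 1 < \sigma/2$.
    At most $\ell - 1$ rounds $t$ of the nap have $e \notin H_t$.
    By~\eqref{eq:step}, the slack can fall only in these rounds, and by at most $1$ in each.
    If $\ell = 1$, it does not fall at all.
    If $\ell \ge 2$, then $\sigma > 2$, and the slack stays above $\sigma/2 > 1$.
    Since $s \ge 1$, the first assertion follows by induction over the naps.

    Now let $k \le \ell$ be the number of rounds of the nap, and let $\sigma'$ be the slack after these rounds.
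    Let $\rho \le \ell - 1$ be the sum of $r_{y_t}(e)$ over the rounds of the nap with $e \notin H_t$.
    By~\eqref{eq:step},
    \begin{equation*}
        \frac{\sigma'}{\sigma} \ \ge\ 1 + \frac{\delta k}{\sigma} - \frac{\rho}{\sigma} \ \ge\ \left( 1 + \frac{\delta k}{\sigma} \right) \left( 1 - \frac{\rho}{\sigma} \right) .
    \end{equation*}
    We have $\ln(1 + x) \ge x/2$ for $x \in [0,1]$ and $\ln(1 - x) \ge -2x$ for $x \in [0, 1/2]$. Therefore,
    \begin{equation*}
        \ln \sigma' - \ln \sigma \ \ge\ \frac{\delta k}{2 \sigma} - \frac{2\rho}{\sigma} \ \ge\ \frac{\delta k}{4 \ell} - \frac{2 \rho}{\ell} \ \ge\ \sum_{t} \frac{\delta/4 - 2 r_{y_t}(e)}{\ell_t(e)} ,
    \end{equation*}
    where $t$ ranges over the rounds of the nap.
    When we sum over the naps of $e$, the left-hand side telescopes.
    The first slack is $s$ and the last is at most $s + 3T \le 4s/\delta$, so the sum is at most $\ln(4/\delta)$.
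    Summing over $e \in F$ proves~\eqref{eq:barrier}.
\end{proof}

\begin{lemma} \label{lemma:certificate}
    Every matching $N \subseteq F_T$ satisfies $w(N) \le \frac{1}{T} \sum_{t=1}^T w(M_t) + 5 \delta K$.
\end{lemma}

\begin{proof}
    The edges of $N$ belong to every $F_t$.
    By~\eqref{eq:budget} and Lemma~\ref{lemma:price},
    \begin{equation*}
        \sum_{e \in N} c_t(e) \ =\ \sum_{e \in N} y_t(e) + r_{y_t}(N \cap H_t) \ \le\ C_{H_t}(y_t) \ \le\ w(M_t) + 3 \delta K .
    \end{equation*}
    The slacks are positive by Lemma~\ref{lemma:slack}, so
    \begin{equation*}
        0 \ \le\ \sum_{e \in N} \sigma_T(e) \ \le\ |N| (s + \delta T) - T w(N) + \sum_{t=1}^T \bigl( w(M_t) + 3\delta K \bigr) .
    \end{equation*}
    Divide by $T$, and use $s = \delta T$ and $|N| \le K$.
\end{proof}

The next lemma transfers a bound on the residuals from the awake edges to all edges.
Its error term depends on the norm of the prices and not on the number of vertices.

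\begin{lemma} \label{lemma:sampling}
    Let $H$ contain each edge $e$ of a set $F'$ independently with probability $p_e$, and let $P := \sum_{e \in F'} p_e$.
    Let $\mathcal{Y} := \{ y \in [0,1]^V \mid \|y\|_2^2 \le 2K \}$. Then
    \begin{equation*}
        \bE \sup_{y \in \mathcal{Y}} \Bigl( \sum_{e \in F'} p_e r_y(e) - r_y(H) \Bigr) \ \le\ 4 \sqrt{K P} .
    \end{equation*}
\end{lemma}

\begin{proof}
    We use the usual symmetrization argument.
    Let $H'$ be an independent copy of $H$, and let $\xi_e$, $e \in F'$, be independent uniform signs.
    We have $\sum_e p_e r_y(e) = \bE\, r_y(H')$, and the differences $\one[e \in H'] - \one[e \in H]$ are independent and symmetric.
    Hence, the left-hand side is at most
    \begin{align*}
        \bE \sup_{y \in \mathcal{Y}} \bigl( r_y(H') - r_y(H) \bigr)
        &= \bE \sup_{y \in \mathcal{Y}} \sum_{e \in F'} \xi_e \bigl( \one[e \in H'] - \one[e \in H] \bigr) r_y(e) \\
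        &\le 2\, \bE \sup_{y \in \mathcal{Y}} \sum_{e \in H} \xi_e r_y(e)
        \ \le\ 2\, \bE \sup_{y \in \mathcal{Y}} \sum_{e \in H} \xi_e y(e) .
    \end{align*}
    The last step is Lemma~\ref{lemma:contraction}, applied for fixed $H$ with $\phi_e(x) = \max\{w(e) - x, 0\}$.

    Put $g_v := \sum_{e \in H : v \in e} \xi_e$.
    Then $\sum_{e \in H} \xi_e y(e) = \langle y, g \rangle \le \sqrt{2K} \, \|g\|_2$ for $y \in \mathcal{Y}$.
    Also, $\bE \|g\|_2^2 = 2\, \bE |H| = 2P$.
    The last expression in the display is therefore at most $2 \sqrt{2K} \sqrt{2P} = 4\sqrt{KP}$.
\end{proof}

\begin{lemma} \label{lemma:wakeups}
    The number of wake-ups $X := \sum_{t=1}^T |H_t|$ satisfies $\bE X = O(\lambda |F| / \delta)$.
\end{lemma}

\begin{proof}
    We always have $X \le T |F|$, which proves the lemma when $s = 1$.
    Assume that $s \ge 2$. Then $s \le 2 \delta^2 \lambda |F| / K$, and so
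    \begin{equation} \label{eq:rounds}
        \frac{TK}{\delta^2} \ \le\ \frac{2 \lambda |F|}{\delta} .
    \end{equation}
    Define
    \begin{equation*}
        A := \sum_{t=1}^T \sum_{e \in F_t} \frac{1}{\ell_t(e)} \qquad \text{and} \qquad B := \sum_{t=1}^T \sum_{e \in F_t} \frac{r_{y_t}(e)}{\ell_t(e)} .
    \end{equation*}
    Inequality~\eqref{eq:barrier} bounds $A$ in terms of $B$.
    The following two claims bound $X$ in terms of $A$, and $B$ in terms of $X$.

    \begin{claim} \label{claim:naps}
        $\bE X \le 2\, \bE A + |F|$.
    \end{claim}

    \begin{proof}[Proof of Claim~\ref{claim:naps}]
        Exactly $|F| + X$ naps are begun.
        Consider the sum of $\tau / \ell$ over all of them.
        Given everything that happened before $\tau$ is drawn, the mean of $\tau/\ell$ is $(\ell + 1)/(2\ell) \ge 1/2$.
        The sum thus has expectation at least $(|F| + \bE X)/2$.

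        Every nap of an edge other than its last has exactly $\tau$ rounds, and contributes $\tau/\ell$ to $A$.
        The last nap has $\tau/\ell \le 1$.
        So the sum is at most $A + |F|$, and the claim follows.
    \end{proof}

    \begin{claim} \label{claim:residuals}
        $\bE B \le \frac{\delta}{32} \bE X + 130 \, TK/\delta$.
    \end{claim}

    \begin{proof}[Proof of Claim~\ref{claim:residuals}]
        Fix the execution before the call and the random choices of the adversary.
        Fix a round $t$, and condition on the history $\mathcal{H} = (H_1, \ldots, H_{t-1})$.
        This history determines all earlier prices, slacks, and outputs, and hence all earlier deletions.
        It therefore determines $F_t$, as well as the starting time $a_e < t$ and the window $\ell_t(e)$ of the current nap of each $e \in F_t$.

        A given history occurs if and only if the following three conditions hold.
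        Each finished nap has the prescribed length.
        The last alarm of each deleted edge lies after the last round in which that edge was alive.
        The current alarm of each $e \in F_t$ is at least $t$.
        These conditions restrict each random draw separately.
        Consequently, given $\mathcal{H}$, the alarms of the edges $e \in F_t$ are independent and uniform on the sets $\{t, \ldots, a_e + \ell_t(e)\}$.
        In other words, $H_t$ contains each $e \in F_t$ independently with probability
        \begin{equation*}
            p_e \ =\ \frac{1}{a_e + \ell_t(e) - t + 1} \ \ge\ \frac{1}{\ell_t(e)} .
        \end{equation*}

        Let $P := \sum_{e \in F_t} p_e = \bE[\, |H_t| \mid \mathcal{H}]$.
        For every outcome of $H_t$, Lemma~\ref{lemma:price} gives $y_t \in \mathcal{Y}$ and $r_{y_t}(H_t) \le 2K/\delta$.
        By Lemma~\ref{lemma:sampling},
        \begin{equation*}
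            \bE \Bigl[ \sum_{e \in F_t} \frac{r_{y_t}(e)}{\ell_t(e)} \Bigm| \mathcal{H} \Bigr]
            \ \le\ \bE \Bigl[ \sum_{e \in F_t} p_e r_{y_t}(e) \Bigm| \mathcal{H} \Bigr]
            \ \le\ \frac{2K}{\delta} + 4 \sqrt{KP}
            \ \le\ \frac{130 K}{\delta} + \frac{\delta P}{32} .
        \end{equation*}
        The last step is the AM--GM inequality $4\sqrt{KP} \le 128K/\delta + \delta P/32$.
        Take expectations and sum over $t$.
    \end{proof}

    By~\eqref{eq:barrier}, we have $A \le (4 |F| / \delta) \ln(4/\delta) + 8B/\delta$.
    Together with the two claims, this gives
    \begin{equation*}
        \bE X \ \le\ |F| + \frac{8|F|}{\delta} \ln \frac{4}{\delta} + \frac{16}{\delta} \bE B
        \ \le\ |F| + \frac{8|F|}{\delta} \ln \frac{4}{\delta} + \frac{1}{2} \bE X + 2080 \, \frac{TK}{\delta^2} .
    \end{equation*}
    Since $\bE X$ is finite, we may subtract $\frac12 \bE X$ from both sides.
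    The lemma now follows from~\eqref{eq:rounds}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:watch}]
    Property~(i) is enforced by line~\ref{line:serve}.

    For~(ii), note that $U - 14 \delta K = (1 - 14 \delta W) U > 0$, so a successful round requires $F \ne \emptyset$.
    In such a round, the output loses weight more than $\delta K$.
    Since all weights are at most $1$, more than $\delta K$ edges are deleted.
    Thus, $T/2$ successful rounds account for at least $T \delta K / 2 = sK/2 \ge \delta^2 \lambda |F| / 2$ deletions.

    For~(iii), every round has $w(M_t) \le U$, and more than half of the rounds have $w(M_t) < U - 14 \delta K$.
    The average of $w(M_t)$ is then less than $U - 7 \delta K$, and Lemma~\ref{lemma:certificate} gives the assertion.

    For~(iv), we keep one list of edges for each round, and we ignore alarms later than $T$.
    A deleted edge is marked, and it is discarded when its list is read; this happens at most once per edge.
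    The time to build and dismantle an output matching is charged to the round that computed it.
    Each deletion takes $O(1)$ time, and we count deletions outside $F$ separately in Section~\ref{sec:whole}.
    By Lemma~\ref{lemma:price}, the call takes time $O(|F| + (T + X) \delta^{-1} \log(2W))$.
    Finally, $T \le 1/\delta + \delta \lambda |F|$, and Lemma~\ref{lemma:wakeups} bounds $\bE X$.
\end{proof}

\subsection{Whole Algorithm} \label{sec:whole}

We call $\textsc{Watch}$ repeatedly, and we decrease $K$ whenever it returns $\mathsf{low}$.
There are about $\delta^{-1} \log m$ values of $K$, so passing the entire graph to every call would cost a logarithmic factor.
To avoid this, we hide the $\lfloor \delta K \rfloor$ vertices of largest initial degree.

Let $v_1, \ldots, v_n$ be the vertices sorted by their initial degrees $d_1 \ge \cdots \ge d_n$, and put $d_i := 0$ for $i > n$.
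The resulting method is Algorithm~\ref{alg:whole}.

\begin{algorithm}[t]
    \caption{Decremental algorithm} \label{alg:whole}
    \begin{algorithmic}[1]
        \State $K \gets W m$.
        \While{$K \ge 1$}
            \State Let $F$ be the set of alive edges with no endpoint in $\{ v_i \mid i \le \delta K \}$.
            \If{$\textsc{Watch}(F, K)$ returns $\mathsf{low}$}
                \State $K \gets \lfloor (1 - \delta) K \rfloor$.
            \EndIf
        \EndWhile
        \State Output the empty matching.
    \end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    We may assume that $m \ge 1$ and, by extending the sequence of deletions, that every edge is eventually deleted.
    In this proof, $G$ denotes the current graph.

    \begin{claim} \label{claim:invariant}
        The inequality $W \nu(G) \le K$ always holds.
        Moreover, every call $\textsc{Watch}(F, K)$ satisfies $|F| \le \sum_{\delta K < i \le 3K} d_i$.
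    \end{claim}

    \begin{proof}[Proof of Claim~\ref{claim:invariant}]
        The inequality holds initially, and deletions preserve it.
        Suppose that a call returns $\mathsf{low}$.
        A matching of $G$ has at most $\delta K$ edges at hidden vertices, and its other edges are alive edges of $F$.
        By Proposition~\ref{prop:watch}(iii), we get $\nu(G) < K/W - \delta K$, and hence $W\nu(G) < (1 - \delta) K$.
        Since $W \nu(G)$ is an integer, it is at most the new value of $K$.

        For the second assertion, take a maximal matching of $F$.
        It has at most $2K$ endpoints, none of them is hidden, and they meet every edge of $F$.
        Thus, $|F|$ is at most the sum of the $2K$ largest initial degrees of vertices that are not hidden.
    \end{proof}

    \subparagraph*{Approximation.}
    By the claim, every call meets the assumption of Proposition~\ref{prop:watch}.
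    Whenever the algorithm waits for a deletion, its output therefore has weight at least
    \begin{equation*}
        U - 15 \delta K \ =\ (1 - 15 \delta W) U \ \ge\ (1 - \eps) \nu(G) .
    \end{equation*}
    When $K$ reaches $0$, the graph has no edges.

    \subparagraph*{Total size of the calls.}
    At most $m$ edges are ever deleted.
    By Proposition~\ref{prop:watch}(ii), the sum of $|F| + 1$ over the calls that return $\mathsf{spent}$ is at most $4m / (\delta^2 \lambda)$.

    Each call that returns $\mathsf{low}$ multiplies $K$ by at most $1 - \delta$.
    Hence, there are $O(\delta^{-1} \log(2Wm)) = O(m \lambda / \delta)$ such calls.
    A degree $d_i$ appears in the bound of Claim~\ref{claim:invariant} only when $i/3 \le K < i/\delta$, and this range contains the value $K$ of only $O(\lambda/\delta)$ of these calls.
    Since $\sum_i d_i = 2m$, the sum of $|F| + 1$ over these calls is $O(m \lambda / \delta)$.

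    As $\lambda^2 = O(1/\delta)$, the sum of $|F| + 1$ over all calls is $O(m / (\delta^2 \lambda))$ in every execution.

    \subparagraph*{Time.}
    The vertices are bucket-sorted in $O(n + m)$ time.
    We keep the alive edges without hidden endpoints in a doubly linked list.
    An edge $\{v_i, v_j\}$ with $i < j$ enters this list, if it is still alive, when $\delta K$ is first below $i$, and it leaves when it is deleted.
    Since $K$ only decreases, maintaining the list and receiving all deletions take $O(n + m)$ time in total.

    Proposition~\ref{prop:watch}(iv) holds conditionally on the execution before each call.
    Summing over the calls, the expected total time is
    \begin{equation*}
        O(n + m) + O\!\left( \frac{m}{\delta^2 \lambda} \cdot \frac{\lambda \log(2W)}{\delta^2} \right) \ =\ O\!\left( n + \frac{m \log(2W)}{\delta^4} \right) .
    \end{equation*}
    Since $\delta = \Theta(\eps/W)$, the theorem follows.
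\end{proof}

\subsection{Computing Prices in Linear Time} \label{sec:prices}

We still owe the procedure $\textsc{Price}$.
Following the existence proof in~\cite{Terao26}, we spread the large odd sets over their vertices and leave the small odd sets to the budget.

\begin{proof}[Proof of Lemma~\ref{lemma:price}]
    Lemma~\ref{lemma:static} gives a matching $M$ and an odd-set cover $(u, z)$ of value $D \le (1 + \delta) w(M)$.
    Call an odd set $S$ \emph{small} if $|S| \le 1/\delta$, and \emph{large} otherwise. Set
    \begin{equation*}
        y_v := \min \Bigl\{ 1, \ u_v + \frac{1}{2} \sum_{S \ni v, \ S \text{ large}} z_S \Bigr\} .
    \end{equation*}
    Two traversals of the laminar forest compute the sizes of the sets and then $y$, in $O(|H| + 1)$ time.

    Every edge $e \in H$ satisfies
    \begin{equation} \label{eq:small}
        r_y(e) \ \le \sum_{S \supseteq e, \ S \text{ small}} z_S .
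    \end{equation}
    Indeed, if an endpoint of $e$ has price $1$, then $r_y(e) = 0$.
    Otherwise, $y(e) \ge u(e) + \sum_{S \supseteq e, \, S \text{ large}} z_S$, and~\eqref{eq:small} follows from the covering constraint of $e$.

    A matching has at most $(|S| - 1)/2$ edges inside an odd set $S$.
    Moreover, a large set satisfies $|S| \le (1 + \delta)(|S| - 1)$, because $1/\delta$ is an integer.
    By~\eqref{eq:small},
    \begin{equation*}
        C_H(y) \ \le\ u(V) + \sum_{S \text{ large}} z_S \frac{|S|}{2} + \sum_{S \text{ small}} z_S \frac{|S| - 1}{2} \ \le\ (1 + \delta) D \ \le\ (1 + 3\delta) w(M) .
    \end{equation*}
    A small set contains at most $|S| (|S| - 1)/2 \le \delta^{-1} (|S| - 1)/2$ edges.
    So~\eqref{eq:small} also gives $r_y(H) \le D/\delta \le 2 w(M)/\delta$.
    Finally, $\|y\|_2^2 \le y(V) \le C_H(y) \le 2 w(M)$.
\end{proof}

\section{Further Results} \label{sec:further}

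\subsection{Edge Insertions}

We now prove Theorem~\ref{thm:incremental}.
The algorithm maintains a maximal matching $M_0$ greedily.
After the first insertion, let $K$ be the least power of two with $K \ge 2|M_0|$.
Every matching then has at most $K$ edges, and $K < 4 |M_0| \le 4 W \nu(G)$.
A \emph{stage} is a maximal period during which $K$ does not change.

The output matching $M$ is initially empty.
During a stage, we run Algorithm~\ref{alg:improve} again and again.
If an insertion changes $K$, we abandon the current run, keep $M$, and start a new run.
We write $\one_S$ for the indicator vector of $S$, and $\Pi$ for the Euclidean projection onto $[0,1]^V$.

\begin{algorithm}[t]
    \caption{One run of the incremental algorithm} \label{alg:improve}
    \begin{algorithmic}[1]
        \State $H \gets \emptyset$ and $y \gets 0$.
        \For{$t = 1, 2, \ldots, 1/\delta^2$}
            \State Apply Lemma~\ref{lemma:static} to the edges of $H$ with positive residual, with weights $r_y$. Let $J$ be the matching found.
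            \State Let $Z$ consist of the $\lfloor \delta K \rfloor$ vertices of $V(M_0)$ of largest current degree.
            \State Start the algorithm of Lemma~\ref{lemma:online} with weights $r_y$, and let $Q$ denote its matching. Feed it all edges outside $H$ that avoid $Z$ and have positive residual. \label{line:scan}
            \While{$y(V) + r_y(J) + 6 r_y(Q) \le w(M) + 66 \delta K$} \label{line:test}
                \State Wait for an insertion, and feed the new edge if its residual is positive.
            \EndWhile
            \State $h \gets \one_{V(J)} + 6 \cdot \one_{V(Q)}$, \ $y \gets \Pi(y + \delta (h - \one_V))$, \ and $H \gets H \cup Q$.
        \EndFor
        \State Replace $M$ by the matching returned by $\textsc{Price}(H)$.
    \end{algorithmic}
\end{algorithm}

\begin{lemma} \label{lemma:improve}
    Every completed run of Algorithm~\ref{alg:improve} increases $w(M)$ by more than $\delta K$.
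\end{lemma}

\begin{proof}
    Let $y_t$ be the price vector at the start of iteration $t$, and let $J_t$, $Q_t$, and $h_t$ be the values at its end.
    Define $f_t(x) := x(V) + r_x(J_t) + 6 r_x(Q_t)$.
    The test in line~\ref{line:test} eventually failed, so $f_t(y_t) > w(M) + 66 \delta K$ for every $t$, where $M$ is the old output.

    Let $(M', x) := \textsc{Price}(H)$ for the final set $H$.
    Each $J_t$ is a matching in $H$, and the sets $Q_t$ are pairwise disjoint subsets of $H$.
    By Lemma~\ref{lemma:price},
    \begin{equation} \label{eq:witness}
        \delta^2 \sum_t f_t(x) \ \le\ C_H(x) + 6 \delta^2 r_x(H) \ \le\ w(M') + 15 \delta K .
    \end{equation}

    Each edge $e \in J_t \cup Q_t$ has positive residual under $y_t$, so $r_x(e) \ge r_{y_t}(e) + y_t(e) - x(e)$. Hence
    \begin{align*}
        f_t(y_t) - f_t(x) &\le \langle \one_V - h_t, y_t - x \rangle \\
        &= \langle \one_V - h_t, y_{t+1} - x \rangle + \langle h_t, y_{t+1} - y_t \rangle + y_t(V) - y_{t+1}(V) .
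    \end{align*}
    Since $y_{t+1}$ is a projection onto a convex set containing $x$, we have
    \begin{align*}
        \delta \langle \one_V - h_t, y_{t+1} - x \rangle &\le \langle y_t - y_{t+1}, y_{t+1} - x \rangle \\
        &= \tfrac12 \bigl( \|y_t - x\|_2^2 - \|y_{t+1} - x\|_2^2 - \|y_{t+1} - y_t\|_2^2 \bigr) .
    \end{align*}
    Also, $\langle h_t, y_{t+1} - y_t \rangle \le \frac{\delta}{2} \|h_t\|_2^2 + \frac{1}{2\delta} \|y_{t+1} - y_t\|_2^2$ and $\|h_t\|_2^2 \le (7 \sqrt{2K})^2 = 98K$. Thus,
    \begin{equation*}
        f_t(y_t) - f_t(x) \ \le\ \frac{\|y_t - x\|_2^2 - \|y_{t+1} - x\|_2^2}{2\delta} + y_t(V) - y_{t+1}(V) + 49 \delta K .
    \end{equation*}
    We sum over the $1/\delta^2$ iterations and use $y_1 = 0$ and $\|x\|_2^2 \le 2K$.
    This gives $\delta^2 \sum_t (f_t(y_t) - f_t(x)) \le 50 \delta K$.
    With~\eqref{eq:witness}, we conclude that $w(M) + 66 \delta K < w(M') + 65 \delta K$.
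\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:incremental}]
    We check the approximation ratio and then the time.

    \subparagraph*{Approximation.}
    Suppose that the algorithm is waiting for an insertion, and let $N$ be a maximum weight matching of the current graph.
    At most $\delta K$ edges of $N$ meet $Z$, and all other edges of $N \setminus H$ with positive residual have been fed.
    So $r_y(N \setminus H) \le 6 r_y(Q) + \delta K$ by Lemma~\ref{lemma:online}.
    Lemma~\ref{lemma:static} gives $C_H(y) \le y(V) + r_y(J) + \delta K$.
    Using $w(e) \le y(e) + r_y(e)$, inequality~\eqref{eq:budget}, and line~\ref{line:test}, we obtain
    \begin{equation*}
        \nu(G) \ \le\ C_H(y) + r_y(N \setminus H) \ \le\ w(M) + 68 \delta K \ \le\ w(M) + 272 \delta W \nu(G) \ \le\ w(M) + \eps \nu(G) .
    \end{equation*}

    \subparagraph*{Time.}
    Since $w(M) \le K$, Lemma~\ref{lemma:improve} allows at most $1/\delta$ completed runs in a stage.
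    A stage therefore has $O(\delta^{-3})$ iterations.

    In an iteration, $|H| \le K/\delta^2$, the vector $y$ is supported on $V(H)$, and all residuals are multiples of $\delta/W$.
    The set $Z$ is found by linear-time selection.
    Apart from line~\ref{line:scan} and $O(1)$ time per insertion, the iteration thus takes $O(K \lambda \delta^{-3})$ time.
    The same bound covers the last line of a run.
    The values of $K$ over all stages sum to $O(\mu)$, so these costs total $O(m + \mu \lambda \delta^{-6})$.

    Since $M_0$ is maximal, line~\ref{line:scan} only needs the adjacency lists of $V(M_0) \setminus Z$.
    Let $d_1 \ge d_2 \ge \cdots$ now denote the degrees of the final graph, followed by zeros.
    The $i$-th largest current degree in $V(M_0)$ is at most $d_i$, so the scan takes time $O(\sum_{\delta K < i \le K} d_i)$.
    Each $d_i$ appears in this sum for $O(\lambda)$ stages.
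    All scans together therefore take $O(m \lambda \delta^{-3})$ time.
    Adding $O(n)$ for initialization and substituting $\delta = \Theta(\eps/W)$ finishes the proof.
\end{proof}

\subsection{Remaining Questions}

\begin{itemize}
    \item \textbf{Derandomization.}
    The random alarms are needed only for Lemma~\ref{lemma:wakeups}.
    We do not know whether constant update time under deletions is possible deterministically.
    \item \textbf{Dependence on $\eps$.}
    In bipartite graphs, the bound of~\cite{JJST22} has a smaller power of $1/\eps$ than ours, at the cost of logarithmic factors.
    It would be interesting to obtain both advantages at once.
    \item \textbf{Large weights.}
    Our bounds are polynomial in $W$.
    Bernstein et al.~\cite{BCDLST25} reduce dynamic matching with polynomially bounded weights to the weight range $\Poly(1/\eps)$.
    This is the natural way to remove the dependence on $W$, but we do not carry out the combination here.
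\end{itemize}

\end{document}
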